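# On Kodaira energy of polarized foliations

Claude

*Autonomous unpublished manuscript*

## Introduction

A *foliated log variety* is a triple $(V,\mathcal F,B)$, where $V$ is a normal complex projective variety, $\mathcal F\subset T_V$ is a foliation, and $B\ge0$ is a $\mathbb Q$-divisor such that $K_{\mathcal F}+B$ is $\mathbb Q$-Cartier. Its Kodaira energy with respect to a big $\mathbb Q$-bundle $L$ is
$$\kappa\epsilon(V,\mathcal F,B,L)=-\inf\{t\mid K_{\mathcal F}+B+tL\text{ is big}\}.$$
For $\mathcal F=T_V$ this is the invariant studied by Fujita. His theorem [F; (2.2)] treats log terminal threefolds with $\kappa\epsilon<0$, under a log ampleness assumption. It says that $\kappa\epsilon$ is rational, and that $K_V+B-\kappa\epsilon L$ defines a fibration on some birational transform of $V$.

For $\mathcal F=T_V$ the restriction on the dimension was removed by [BCHM]. The corresponding minimal model theory is also known for algebraically integrable foliations on klt varieties ([LMX], [C+]). For foliations with transcendental leaves, the published results known to me concern dimension at most three or rank one (see [CS1], [Mc] and the survey [CS2]).

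In §2 we prove the fibration theorem for log canonical foliations of **any rank in any dimension**, with no assumption on the algebraicity of the leaves. We also obtain the finite generation of the ring of $K_{\mathcal F}+B+A$ for ample $A$. We assume that $V$ is of klt type and that $\mathcal F$ has one log smooth birational model in the sense of (1.4). The latter condition is automatic if $\mathcal F=T_V$, if $\mathcal F$ is algebraically integrable, or if $\dim V\le3$. It also holds for every locally free log canonical foliation on a manifold.

The proof uses the divisors $K_t=(1-t)K_V+tK_{\mathcal F}$, which appear in work of Pereira–Svaldi and Spicer–Svaldi and are central to [C+]. Starting from [BCHM] at $t=0$, we show that minimal models for $K_s$ yield minimal models for $K_t$ whenever $0<t-s\le(1-s)/(4\dim V)$. The new ingredient is a differential inequality for the volumes of the divisors which could obstruct this step. It rests on the positivity theorems of Campana and Păun [CP], which are adapted to our purpose in §1.

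In §3 we show that the possible Kodaira energies are controlled by the rank of $\mathcal F$ alone, and we state what remains open.

## §1. Preliminaries

**(1.1)** Varieties and their models are normal and projective over $\mathbb C$, except in local arguments. Divisors have real coefficients, and pull-backs to higher models are usually not indicated. A *place* is a prime divisor on some birational model.

Let $D$ be a big $\mathbb R$-Cartier divisor on $X$. Put
$$\sigma_P(D)=\inf\{\operatorname{ord}_PD'\mid 0\le D'\equiv D\},\qquad N_\sigma(D)=\sum_{P\subset X}\sigma_P(D)P .$$
Call a place *negligible* for $D$ if it is exceptional over $X$ or is a component of the augmented base locus $\mathbf B_+(D)$. Every place with $\sigma_P(D)>0$ is negligible. We use two facts from [FKL; Theorems A and B].

(a) Let $\Gamma\ge0$ be a combination of negligible places on a $\mathbb Q$-factorial model. Then $H^0(k(D+\Gamma))=H^0(kD)$ for all $k>0$. In particular $\operatorname{vol}(D+\Gamma)=\operatorname{vol}(D)$ and $\sigma_P(D+\Gamma)=\sigma_P(D)+\operatorname{ord}_P\Gamma$.

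(b) If $x>\sigma_P(D)$, then $\operatorname{vol}(D-xP)<\operatorname{vol}(D)$.

**(1.2)** Let $X$ be $\mathbb Q$-factorial and klt, and let $\alpha(P)>0$ denote the log discrepancy of $P$ with respect to $X$. For big $D$, choose a resolution $X_1\to X$ on which $D\equiv A_1+C$, with $A_1$ ample and $C\ge0$ supported on negligible places.

**Lemma.** *For each $\varepsilon>0$ there is a model $X_\varepsilon\to X_1$ with the following property. On every $\mathbb Q$-factorial model $U\to X_\varepsilon$ we can write $D\equiv M+N$, where $M$ is ample, $N\ge0$ is supported on negligible places, and*
$$\sigma_P(D)\le\operatorname{ord}_PN\le\sigma_P(D)+\varepsilon\alpha(P)\quad\text{for all }P\subset U.$$

*Proof.* Since $X$ is klt, we may choose $0<\kappa<1$ with $\kappa\operatorname{ord}_PC\le\varepsilon\alpha(P)/2$ for all places $P$. On $X_1$ write $D\equiv D'+A''+\kappa C$, where $D'$ is rational and both $A''$ and $D'-(1-\kappa)D$ are ample.

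Let $\mathcal J_k=\mathcal J(\|kD'\|)$, for divisible $k$. There is a fixed ample $H$ such that $\mathcal O(kD'+H)\otimes\mathcal J_k$ is globally generated. Moreover, subadditivity gives $\operatorname{ord}_P\mathcal J_k\le k\sigma_P(D')\le k\sigma_P(D)$ (see [L; §11.2]).

Take $k$ with $A''-H/k$ ample, and let $X_\varepsilon$ principalize $\mathcal J_k$. Then take for $N$ the sum of $\frac1k\operatorname{div}\mathcal J_k$, of $\kappa C$, and of a sufficiently small effective divisor which is exceptional and anti-ample over $X_1$. ∎

**(1.3)** A foliation is a nonzero saturated subsheaf of the tangent sheaf which is closed under brackets. We use the same letter for its transforms on all models. Put $e(P)=0$ if $P$ is $\mathcal F$-invariant, and $e(P)=1$ otherwise. For $0\le t\le1$ and a reduced divisor $E$, set
$$K_t=(1-t)K_X+tK_{\mathcal F},\qquad \iota_t(P)=1-t+te(P),\qquad E_t=\sum_{P\subset E}\iota_t(P)P.$$
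If $K_t+\Delta$ is $\mathbb R$-Cartier and $P$ lies on $\pi:U\to X$, define
$$a_t(P,\Delta)=\iota_t(P)+\operatorname{ord}_P\bigl(K_{t,U}-\pi^*(K_t+\Delta)\bigr).$$
We call $\Delta$ *$t$-lc* if all these numbers are nonnegative. For $t=0$ this is the usual log canonicity. For $t=1$ it is, by definition, log canonicity of $(X,\mathcal F,\Delta)$.

If a nef divisor $M$ on a higher model is given, with push-forward $M_X$, we define discrepancies in the same way using $K_{t,U}+M$ and $K_t+\Delta+M_X$.

For a rational polyvector or differential form, let $o_P$ denote its order along $P$ in a frame which is logarithmic along $P$. If $\theta$ spans $\det\mathcal F$ and $K_{\mathcal F}=-\operatorname{div}\theta$, then the coefficient of $P$ in $K_{\mathcal F}+e(P)P$ is $-o_P(\theta)$.

Suppose that $X$ is smooth and $\Sigma$ is a simple normal crossing (snc) divisor. Let $\Omega$ and $\omega$ be local generators of $\det\Omega^1_X(\log\Sigma)$ and of the determinant of the logarithmic conormal sheaf of $\mathcal F$. Then
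$$a_0(P,\Sigma_0)=o_P(\Omega),\qquad a_1(P,\Sigma_1)=o_P(\Omega)-o_P(\omega).$$
Taking $\Sigma=0$ and passing to local covers, we see that $a_t(P,\Delta)$ is nonincreasing in $t$ whenever $X$ has quotient singularities.

**(1.4)** *Definition.* A *log smooth model* of $\mathcal F$ is a birational model $X$ with a reduced divisor $\Sigma$ satisfying three conditions.

- $(X,\Sigma)$ is the coarse space of a smooth Deligne–Mumford stack with an snc divisor, and stabilizers are trivial in codimension one away from $\Sigma$.
- $\mathcal F(-\log\Sigma)=\mathcal F\cap T(-\log\Sigma)$ is locally free on this stack.
- $\Sigma_1$ is $1$-lc.

Such an $X$ is $\mathbb Q$-factorial and klt, and $\Sigma_t$ is $t$-lc for every $t$. We call $\mathcal F$ *resolvable* if it has a log smooth model.

A manifold with a locally free log canonical foliation is its own log smooth model, with $\Sigma=0$. This includes regular foliations of any rank and log canonical foliations of rank one. Algebraically integrable foliations are resolvable by toroidalization [AK]. Foliations on threefolds are resolvable by [Ca] and [MP].

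**(1.5) Lemma.** *Let $X$ be smooth, $\Sigma$ snc, and $\Sigma_1$ $1$-lc.*

(a) *If $p:X'\to X$ is smooth and $H\subset X'$ is a divisor smooth over $X$, then $(p^*\Sigma+H)_1$ is $1$-lc for $p^{-1}\mathcal F$.*

(b) *If $\partial$ is a section of $\mathcal F(-\log\Sigma)$ and $\partial x=1$, then $(\Sigma+\{x=0\})_1$ is $1$-lc.*

*Proof.* The hypothesis is equivalent to the following condition, which is analytically local.

$(*)$ For every holomorphic map $\phi$ from a polydisc to $X$ with $\phi^*\Omega\ne0$, we have $o(\phi^*\omega)\le o(\phi^*\Omega)$ along the hyperplane $z_1=0$.

Clearly $(*)$ implies the hypothesis. Conversely, work at a general point of the hyperplane, and repeatedly blow up the Zariski closure of its image. While this closure has codimension at least two, each blow-up lowers the order of the pull-back of a local volume form. So the closure eventually has codimension at most one. At its generic point, the hypothesis gives $\Omega=\omega\wedge\gamma$ for a logarithmic form $\gamma$, and $(*)$ follows.

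For (a), compose $\phi$ with $p$. For (b), the flow of $\partial$ identifies $(X,\mathcal F,\Sigma)$ locally with the pull-back of a triple on $\{x=0\}$. This triple satisfies $(*)$, as one sees by using the maps $\phi\times\mathrm{id}$. Now apply (a). ∎

**(1.6) Lemma.** *Let $(X,\Sigma)$ be a log smooth model. Given another birational model and finitely many places, there is a log smooth model $(U,\Sigma_U)$ dominating both models, such that $\Sigma_U$ contains the given places and all divisors exceptional over $X$.*

*Proof.* We use the principalization theorem of [ABTW]. On a smooth foliated logarithmic orbifold, it makes any nonzero ideal monomial in the boundary by finitely many weighted blow-ups. Their centres are adapted to the boundary and *aligned* with the foliation, and each exceptional divisor is added to the boundary.

Alignment means that $\mathcal F(-\log\Sigma)$ is locally generated by two kinds of fields. The first are coordinate fields $\partial_i=\partial/\partial x_i$ for $i\le l$, where the $x_i$ are among the coordinates of the centre and have weights $w_i$. The second are fields $\nabla_j$ which kill $x_1,\dots,x_l$ and preserve the weighted centre.

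It suffices to check that such a blow-up preserves (1.4). We may assume that the $\partial_i,\nabla_j$ form a basis. If $E=\{y=0\}$ is the exceptional divisor, then $y^{w_i}\partial_i$ and $\nabla_j$ are logarithmic fields on the blow-up. Hence $a_1(E,\Sigma_1)\le\sum w_i$. On the other hand, repeated use of (1.5)(b) gives
$$a_1(P,\Sigma_1)\ge\sum\operatorname{ord}_Px_i\ge\Bigl(\sum w_i\Bigr)\operatorname{ord}_PE$$
for every place $P$. So equality holds for $P=E$, and the above fields form a basis of the new logarithmic foliation. The displayed inequality then says that the new boundary is $1$-lc. ∎

**(1.7)** *Definition.* A *semiample model* of an $\mathbb R$-Cartier divisor $D$ on $X$ is a birational contraction $X\dashrightarrow Y$ onto a $\mathbb Q$-factorial klt variety, such that $D_Y$ is semiample and $D-D_Y$ is effective and exceptional over $Y$ on a common resolution.

For big $D$, we call such a model *good* if two further conditions hold: every contracted divisor $P$ has $\sigma_P(D)>0$, and $lD_Y-(K_Y+\Xi)$ is ample for some $l>0$ and some klt pair $(Y,\Xi)$.

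**Lemma.** *Suppose that $D_m=D+mM$ is big and has a good model for every $m$ in a compact interval. Then the interval is a finite union of closed subintervals, on each of which the $D_m$ have a common semiample model.*

*Proof.* Let $Y$ be a good model of $D_m$, and let $Y\to Z$ be the birational morphism defined by $D_{m,Y}$. Then $Y$ is of Fano type over $Z$. By [BCHM] we can run an $M_Y$-MMP over $Z$, ending with a model $Y^+$ on which $M$ is relatively semiample.

For small $h\ge0$, the divisor $D_{m+h}$ is semiample on $Y^+$. The difference $D_{m+h}-D_{m+h,Y^+}$ has nonnegative coefficients along the divisors of $X$; for those contracted on $Y$ we use $\sigma_P(D_m)>0$. By the negativity lemma this difference is effective. Argue likewise with $-M$, and use compactness. ∎

**(1.8)** Every foliation $\mathcal G$ is the pull-back, under a dominant rational map $f$ with connected general fibres, of a foliation $\mathcal G'$ (possibly zero) with the following property: no positive-dimensional algebraic subvariety through a very general point is tangent to $\mathcal G'$ (see [LPT]). The foliation $\mathcal H$ by the fibres of $f$ is the *algebraic part* of $\mathcal G$.

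**Lemma.** *Let $\mathcal G$ be a foliation on a smooth variety on which $f$ is a morphism, and let $F$ be a very general fibre. Let $\Delta$ be a boundary with snc support, and let $M$ be nef. Then $K_{\mathcal G}|_F=K_F$. Moreover $K_{\mathcal G}+\Delta+M$ is pseudo-effective if and only if its restriction to $F$ is.*

*Proof.* The first assertion and the "only if" part are clear. For the converse, add a small ample divisor and choose a general member. This reduces us to the case where $M=0$ and $\Delta$ is rational.

Pass to a higher smooth model on which $f$ is prepared in the sense of [CP], and on which every divisor with image of codimension at least two is exceptional over the original variety. Add the exceptional divisors to $\Delta$. We use two results of Campana and Păun.

- $K_{\mathcal G'}$ is pseudo-effective, since otherwise $\mathcal G'$ would contain a nonzero algebraically integrable subfoliation [CP; Theorem 1.1].
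- $K_{\mathcal H}+\Delta$ is pseudo-effective, since $K_F+\Delta|_F$ is [CP; Theorem 3.4].

The generic isomorphism $\mathcal G/\mathcal H\to f^*\mathcal G'$ shows that $K_{\mathcal G}-K_{\mathcal H}-f^*K_{\mathcal G'}$ is effective modulo exceptional divisors. Add up and push forward. ∎

**(1.9) Restriction Theorem.** *Let $Y$ be $\mathbb Q$-factorial and klt, with a foliation $\mathcal F$. Let $E$ be a reduced divisor with $(Y,E)$ lc, let $\Delta\ge0$ have no component in $E$, and let $M$ be nef on a higher model. Put*
$$\Theta_u=K_u+E_u+\Delta+M_Y,$$
*and let $a_u(P)$ be the corresponding discrepancies. Let $S$ be the normalization of a component of $E$. Suppose that, for some $s\in[0,1]$, all $a_s(P)$ are nonnegative and $\Theta_s|_S$ is pseudo-effective. Then $\Theta_1|_S$ is pseudo-effective.*

*Proof.* We degenerate $\mathcal F$ to the normal cone of $S$.

*Step 1.* Choose rational polyvectors $\theta^0,\theta^1$ spanning $\det T_Y$ and $\det\mathcal F$, with $o_S(\theta^i)=0$. Use them to define the canonical divisors, and move $M$ off $S$. Then $\Theta_u$ does not contain $S$.

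The graded ring of the valuation $\operatorname{ord}_S$ is $\mathbb C(S)[x^{\pm1}]$. Vector fields logarithmic along $S$ induce $\mathbb C^*$-invariant derivations of this ring, compatibly with brackets. Thus $\mathcal F$ induces a $\mathbb C^*$-equivariant foliation $\overline{\mathcal F}$ of the same rank on $S\times\mathbb P^1$, and the $\theta^i$ induce nonzero polyvectors $\bar\theta^i$. On any sufficiently high equivariant model $\bar U$ of $S\times\mathbb P^1$, write
$$\Theta_u|_S=K_{u,\bar U}+\bar\Delta_u+M|_S,\qquad\bar\Delta_u=\sum_R\bigl(\iota_u(R)-\bar a_u(R)\bigr)R .$$
Here $R$ runs over the $\mathbb C^*$-stable prime divisors. For $R=S\times0$ and $R=S\times\infty$ we have $\bar a_u(R)=0$.

Any other stable place $R$ restricts on $\mathbb C(S)$ to $c\operatorname{ord}_T$, for some place $T$ of $S$ and some $c>0$. Take a smooth model of $Y$ with coordinates $(x,y,z_j)$ at the generic point of $T$, such that $S=\{x=0\}$ and $T=\{x=y=0\}$. Being stable, $R$ is monomial in $(x,y)$.

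Let $P$ be the monomial place of $Y$ with weights $(w,1)$, where $w\gg0$. The fields $x\partial_x,y\partial_y,\partial_{z_j}$ form a logarithmic frame at both $P$ and $R$. For a fixed function $h$ regular at the generic point of $S$, we have $\operatorname{ord}_Ph=\operatorname{ord}_T(h|_S)$ if $h|_S\neq0$, and otherwise $\operatorname{ord}_Ph\to\infty$ with $w$. Apply this to the coefficients of the $\theta^i$ and to local equations of $\Theta_u$ and $M$. We get $\bar a_u(R)=c\,a_u(P)$. Hence
$$\bar a_s(R)\ge0\quad\text{for every stable }R.\tag{1}$$

*Step 2.* Let $R=T\times\mathbb P^1$, where $T$ is a prime divisor on $S$ itself. We claim that
$$\bar a_1(R)\le\bar a_0(R)\le1,\qquad\text{and}\qquad\bar a_1(R)\le0\ \text{ if }e(R)=0.\tag{2}$$
The terms $\Delta$ and $M$ lower $\bar a_0$ and $\bar a_1$ by the same nonnegative amount, so we may omit them.

At a general point of the image of $T$, the variety $Y$ is a quotient of a smooth germ by a finite group acting freely in codimension one. Since $(Y,E)$ is lc, on this germ $E=\{xy^b=0\}$ with $b\in\{0,1\}$, and $T$ corresponds to the divisor $y=0$ on $\{x=0\}$. Let $\mu$ be the ramification index along $T$.

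Then $\bar a_0(R)=(1-b)/\mu$. A generator of $\det\mathcal F(-\log E)$ is a regular polyvector in the fields $x\partial_x,\,y^b\partial_y,\,\partial_{z_j}$. Therefore $\bar a_1(R)\le(1-b)/\mu$. If $\bar a_1(R)>0$, then $b=0$ and some term involving $\partial_y$ has a coefficient which does not vanish along $T$. In that case $R$ is not invariant. This proves (2).

*Step 3.* The algebraic part of $\overline{\mathcal F}$ is equivariant. So we can choose $\bar U$ smooth and equivariant, such that this algebraic part is given by a morphism and $\bar\Delta_s$ has snc support. Let $F$ be a very general fibre. Let $\Delta^+$ be the positive part of the horizontal part of $\bar\Delta_s$. Its components are not invariant, and it is a boundary by (1).

Since $K_{s,\bar U}|_F=K_F$, our hypothesis implies that $K_F+(\Delta^++M)|_F$ is pseudo-effective. By (1.8), so is $K_{\overline{\mathcal F}}+\Delta^++M|_S$. By (2), we have $\Delta^+\le\bar\Delta_1$ along every divisor of $S\times\mathbb P^1$. Pushing forward to $S\times\mathbb P^1$ shows that $\Theta_1|_S$ is pseudo-effective. ∎

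**(1.10) Corollary.** *If $s<1$, the assumption in (1.9) that $(Y,E)$ is lc follows from the other assumptions.*

For algebraically integrable foliations, a statement of this kind is proved in [C+].

*Proof.* The divisor $E_s$ is $s$-lc. Take a $\mathbb Q$-factorial dlt modification $(Y',E')\to(Y,E)$. Thus $K_{Y'}+E'$ is nef over $Y$, and every exceptional divisor $P$ lies in $E'$ and has $a_0(P,E_0)\le0$.

By the cone theorem, $K_{Y'}+E'+H$ is nef for a sufficiently ample $H$ on $Y$. Apply (1.9) on $Y'$ with $s=0$. It shows that the exceptional divisor $\sum a_1(P,E_1)P$ is pseudo-effective over $Y$ on each component of $E'$.

A nonzero effective exceptional divisor is negative on a family of contracted curves covering one of its components [BCHM; 3.6.2]. Applying this to the positive part of $\sum a_1(P,E_1)P$, we get $a_1(P,E_1)\le0$ for all exceptional $P\subset Y'$. Since $a_s(P,E_s)\ge0$ and $s<1$, it follows that $a_0(P,E_0)=0$. So the modification is crepant, and $(Y,E)$ is lc. ∎

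## §2. Adjoint fibration

**(2.1)** *Definition.* Let $(V,\mathcal F,B)$ be log canonical. Following [F; (1.9)], we call a $\mathbb Q$-bundle $A$ *log ample* if it is nef and there is an effective $\mathbb Q$-Cartier $\mathbb Q$-divisor $E$ such that $A-E$ is ample and $(V,\mathcal F,B+E)$ is log canonical. We say that $V$ is *of klt type* if $(V,\Xi)$ is klt for some $\Xi$.

**(2.2) Theorem.** *Let $(V,\mathcal F,B)$ be a log canonical foliated log variety of any dimension and rank, with $V$ of klt type and $\mathcal F$ resolvable. Suppose that $K_{\mathcal F}+B$ is not pseudo-effective. Let $L$ be a big $\mathbb Q$-bundle such that $K_{\mathcal F}+B+aL$ is log ample for some rational $a>0$.*

*Then $\kappa\epsilon=\kappa\epsilon(V,\mathcal F,B,L)$ is rational. Moreover there are a birational contraction $V\dashrightarrow V'$ and a fibration $\Phi:V'\to W$ such that*

1) *$W$ is normal and $\dim W<\dim V$;*

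2) *$V'$ is $\mathbb Q$-factorial and klt, and $(V',\mathcal F',B')$ is log canonical;*

3) *$K_{\mathcal F'}+B'-\kappa\epsilon L'=\Phi^*H$ for an ample $\mathbb Q$-bundle $H$ on $W$.*

*Here the primes denote proper transforms.*

We shall deduce this in (2.11) from the following result.

**(2.3) Theorem.** *Let $V$ be of klt type, let $\mathcal F$ be resolvable, and let $B\ge0$ be a $1$-lc $\mathbb R$-divisor. If $D$ is big and $D-(K_{\mathcal F}+B)$ is ample, then $D$ has a good model.*

**(2.4)** Fix the dimension $n$; we may assume $n\ge2$. For $0\le t<1$ consider the following statement.

$(\mathrm G_t)$ *Let $(X,\Sigma)$ be a log smooth model of dimension $n$, and let $0\le\Delta\le\Sigma_t$. Then every big divisor $D$ with $D-(K_t+\Delta)$ ample has a good model.*

The statement $(\mathrm G_0)$ is the existence of log terminal models for klt pairs with big boundary [BCHM; Theorem 1.2].

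The statements $(\mathrm G_t)$ together imply (2.3). To see this, take $\Xi$ with $(V,\Xi)$ klt, and put $\Delta=tB+(1-t)\Xi$. For $t<1$ close to $1$, the divisor $A=D-(K_t+\Delta)$ is ample, and all $a_t(P,\Delta)$ are positive.

By (1.6) there is a log smooth model $(X,\Sigma)$ over $V$ such that $\Sigma$ contains the exceptional divisors, the transform of $\Delta$, and the support of an effective divisor $E'$ which is anti-ample over $V$. For $0<\varepsilon\ll\varepsilon'\ll1$ we have
$$D+(1-\varepsilon')\sum_{P\text{ exceptional}}a_t(P,\Delta)P=K_{t,X}+\Delta_X+(A-\varepsilon E'),$$
with $0\le\Delta_X\le\Sigma_t$ and $A-\varepsilon E'$ ample. A good model of this divisor contracts all the exceptional divisors, so it is a good model of $D$.

It therefore suffices to prove that
$$(\mathrm G_s)\Longrightarrow(\mathrm G_t)\qquad\text{for }\ t=(1-\delta)s+\delta,\quad0<\delta\le\frac1{4n},$$
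because finitely many such steps reach any $t<1$. We fix such $s$ and $t$, and assume $(\mathrm G_s)$ until the end of (2.10).

**(2.5) Proposition.** *Let $X$ underlie a log smooth model. Let $\Delta\ge0$ satisfy $a_t(P,\Delta)\ge\eta\,\alpha(P)$ for all places $P$, where $\eta>0$. Let $D$ be big, with $A=D-(K_t+\Delta)$ ample.*

*Choose $A'$ with $A'\pm(K_s+\Delta)$ ample, and $m_0>0$ with $m_0D-A'$ big. Put $D_1=K_s+\Delta+m_0D$, and suppose that $\mathbf B_+(D)\subset\mathbf B_+(D_1)$. Then*
$$\sigma_P(D_1)+a_s(P,\Delta)\ge m_0\sigma_P(D)\quad\text{for every place }P.$$

The proof occupies (2.6)–(2.9). We abbreviate $a_u(P)=a_u(P,\Delta)$. By (1.3), $a_s\ge a_t\ge\eta\alpha$. The assertion is trivial if $\sigma_P(D)=0$, so we fix a place $P_0$ which is negligible for $D$.

**(2.6)** Fix $X_1$ and $D\equiv A_1+C$ as in (1.2). Fix also $0<c<m_0$ with $cD-A'$ big, and put $v=\operatorname{vol}(D)$.

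Let $m_1$ be large and put $\varepsilon=\eta/(2m_1)$. By (1.2) and (1.6), we have $D\equiv M+N$ on a log smooth model $(U,\Sigma_U)$ containing $P_0$. We may assume that $\Sigma_U$ contains the transform of $\Delta$ and the sum $E$ of all negligible prime divisors of $U$. **All constants below are independent of $m_1$ and $U$.**

Let $\Delta'$ be the part of the transform of $\Delta$ which is not in $E$. For $m_0\le m\le m_1$ set
$$L_m=K_{s,U}+E_s+\Delta'+mM\equiv K_s+\Delta+mD+\sum_{P\subset E}\bigl(a_s(P)-m\operatorname{ord}_PN\bigr)P.\tag{3}$$

Let $D^+=D-N_\sigma(D)$, computed on $U$. Since $m\varepsilon\alpha\le a_s$, the right side of (3) is at least $K_s+\Delta+mD^+$. Moreover $cD^+-A'$ is pseudo-effective, because $N_\sigma(cD-A')\ge cN_\sigma(D)$. This gives the first inequality below. The second follows from (1.1)(a), since $cD-(K_s+\Delta)$ is big:
$$(m-c)^nv\le\operatorname{vol}(L_m),\qquad\operatorname{vol}(L_m+xC)\le(m+c)^nv\quad(x\ge0).\tag{4}$$

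In particular $L_m$ is big, so $(\mathrm G_s)$ and (1.7) apply. On each of finitely many subintervals of $[m_0,m_1]$, the $L_m$ have a common semiample model $Y$. Write $Q_m=L_{m,Y}$. Its pull-back is the positive part of $L_m$, so it does not depend on the choice of $Y$. Put
$$\Gamma=\sum_{P\subset E}\bigl(a_t(P)+\operatorname{ord}_PN\bigr)P\ \ge0,\qquad g(m)=\Gamma_Y\cdot Q_m^{n-1}.$$
The function $g$ is nonnegative, continuous and piecewise polynomial. We shall show that $g(m_0)\to0$ as $m_1\to\infty$.

**(2.7)** We first prove the upper bound
$$g(m)=O(m^{n-3/2}).\tag{5}$$

Choose $c'>0$ with $c'A_1-(K_s+\Delta)$ ample on $X_1$. Adding this divisor to $L_m$ gives the class
$$(m+c')D+\sum_{P\subset E}a_s(P)P-mN-c'C.$$
If $P\subset E$ is not contracted on $Y$, then $\sigma_P$ vanishes on $L_m$, and hence on this class. By (1.1)(a),
$$0\ge(m+c')\sigma_P(D)+a_s(P)-m\operatorname{ord}_PN-c'\operatorname{ord}_PC\ge\tfrac12a_s(P)-c'\operatorname{ord}_PC.$$
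Since also $\sigma_P(D)\le\operatorname{ord}_PC$, we obtain $\Gamma_Y\le(4c'+1)C_Y$. It remains to bound $C\cdot Q_m^{n-1}$.

Here we follow the proof of the orthogonality estimate of [BDPP]. We use the following form of the Morse inequality [BFJ; Corollary 3.4]. If $\beta$ is nef, $\omega$ is nef and big, $\omega-\beta$ is pseudo-effective, and $\omega\pm C$ are nef, then
$$\operatorname{vol}(\beta+xC)\ge\beta^n+nx\,\beta^{n-1}\!\cdot C-O(x^2)\qquad(0\le x\le1),$$
with a constant depending only on $n$ and $\omega^n$.

Take $\beta=Q_m/m$. By (3) and (1.1)(a), the class $(m+c)D-Q_m$ is pseudo-effective. So one fixed ample $\omega$ on $X_1$ serves for all $m$ and $U$. By (4), $nx\,\beta^{n-1}\cdot C\le O(1/m)+O(x^2)$. Taking $x$ of order $m^{-1/2}$ proves (5).

**(2.8)** Next we show that $g$ grows faster than (5) allows, unless $g(m_0)$ is small.

On $Y$ put $\Theta_u=K_{u,Y}+(E_Y)_u+\Delta'_Y+mM_Y$, so that $\Theta_s=Q_m$ is nef. The discrepancies of $\Theta_s$, with nef part $mM$, are nonnegative on $U$, and they do not decrease on passing to $Y$. By (1.9) and (1.10), $\Theta_1$ is pseudo-effective on every component of $E_Y$. The same holds for $M_Y$ and $A_Y$, which are push-forwards of nef divisors.

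By the definition of $\Gamma$ we have $K_{t,U}+E_t+\Delta'+A\equiv M+\Gamma$. Hence
$$(m+1)M_Y+\Gamma_Y\equiv\Theta_t+A_Y=(1-\delta)Q_m+\delta\Theta_1+A_Y.$$
We intersect this with $\Gamma_Y\cdot Q_m^{n-2}$. On each subinterval,
$$g'(m)=(n-1)M_Y\cdot\Gamma_Y\cdot Q_m^{n-2}\ge0.$$
The Hodge index theorem gives $\Gamma_Y^2\cdot Q_m^{n-2}\le g(m)^2/Q_m^n$. Therefore
$$\frac{m+1}{n-1}\,g'(m)+\frac{g(m)^2}{Q_m^n}\ge(1-\delta)\,g(m).$$

By (4) and (5), there is a constant $m_2\ge m_0$ such that $g(m)/Q_m^n\le\delta$ for $m\ge m_2$. Thus $g(m)/(m+1)^{(1-2\delta)(n-1)}$ is nondecreasing on $[m_2,m_1]$. Using (5) at $m_1$, and $\delta\le1/(4n)$, we conclude that
$$g(m_0)\le g(m_2)=O\bigl(m_1^{\,n-3/2-(1-2\delta)(n-1)}\bigr)=O\bigl(m_1^{-1/(2n)}\bigr).\tag{6}$$

**(2.9)** Put $Q=Q_{m_0}$. Equation (3) and the Khovanskii–Teissier inequality give
$$(Q^n)^{(n-1)/n}\operatorname{vol}(D_1)^{1/n}\le Q^{n-1}\cdot D_1\le Q^n+m_0\,g(m_0).$$
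By (4), $Q^n$ is bounded away from zero. So (6) yields $\liminf_{m_1\to\infty}Q^n\ge\operatorname{vol}(D_1)$.

On the other hand, put $x=m_0\sigma_{P_0}(D)-a_s(P_0)$. Every component of $E$ is negligible for $D_1$. So (3) and (1.1)(a) give $Q^n\le\operatorname{vol}(D_1-xP_0)$. By (1.1)(b) we must have $x\le\sigma_{P_0}(D_1)$. This proves (2.5). ∎

**(2.10)** We now prove $(\mathrm G_t)$. Let $(X,\Sigma)$ and $\Delta$ be as in that statement, and call the given big divisor $D_0$.

Replace $\Delta$ by $(1-\kappa)\Delta$ for a small $\kappa>0$. Since $a_t(P,0)\ge(1-t)\alpha(P)$, we may then assume that $a_t(P,\Delta)\ge2\eta\,\alpha(P)$ for some $\eta>0$ and all $P$.

Choose divisors $0\le C_0'\le C_0$ with $D_0-C_0'$ and $C_0$ ample. Choose $\rho>0$ so small that $D_0-(K_t+\Delta+\rho C_0)$ is ample and $a_t(P,\Delta+\rho C_0)\ge\eta\,\alpha(P)$ for all $P$. For $m\gg0$ put
$$D=D_0-\tfrac1m(K_s+\Delta+\rho C_0).$$
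Then $D-C_0'$ is ample and $\mathbf B_+(D)\subset\mathbf B_+(D_0)$. Proposition (2.5) applies to $\Delta+\rho C_0$, with $m_0=m$ and $D_1=mD_0$. Set
$$\beta_P=m\sigma_P(D_0)+a_s(P,\Delta)-m\sigma_P(D).$$
The proposition says that $\beta_P\ge\rho\operatorname{ord}_PC_0$. Since $\sigma_P(D)\le\operatorname{ord}_PC_0$, we also have $\beta_P\ge\eta\,\alpha(P)-m\operatorname{ord}_PC_0$. Together these give
$$\beta_P\ge\eta'\alpha(P),\qquad\eta'=\eta\rho/(m+\rho).$$

Apply (1.2) to $D$ with $\varepsilon<\eta'/m$. We get $D\equiv M+N$ on a log smooth model $(U,\Sigma_U)$. We may assume that $\Sigma_U$ contains the transform of $\Delta$ and all divisors negligible for $D_0$. The numbers $b_P=a_s(P,\Delta)-m\operatorname{ord}_PN$ satisfy $b_P>-m\sigma_P(D_0)$, and
$$mD_0\equiv K_{s,U}+\sum_{P\subset\Sigma_U}\bigl(\iota_s(P)-b_P\bigr)P+(mM+\rho C_0).$$

Let $\mathcal P$ be the set of prime divisors of $U$ which are exceptional over $X$ or have $\sigma_P(D_0)>0$. For $P\notin\mathcal P$ we have $0<b_P\le\iota_s(P)$. Put
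$$D_U=mD_0+\sum_{P\in\mathcal P}b_PP.$$
Then $D_U$ is the sum of $K_{s,U}$, a divisor between $0$ and $(\Sigma_U)_s$, and an ample divisor.

By (1.1)(a), the multiples of $D_U$ and of $mD_0$ have the same sections, and
$$N_\sigma(D_U)=\sum_{P\in\mathcal P}\bigl(m\sigma_P(D_0)+b_P\bigr)P$$
has support exactly $\mathcal P$. By $(\mathrm G_s)$, the divisor $D_U$ has a good model. This model contracts exactly $\mathcal P$, so it is a good model of $D_0$. This proves $(\mathrm G_t)$, and with it Theorem (2.3). ∎

**(2.11)** *Proof of (2.2).* Put $K=K_{\mathcal F}+B$, $A=K+aL$ and
$$D_\lambda=K+\lambda A=(1+\lambda)\Bigl(K+\frac{a\lambda}{1+\lambda}L\Bigr).$$
Let $\tau>0$ be the least $\lambda$ for which $D_\lambda$ is pseudo-effective. Then $\kappa\epsilon=-a\tau/(1+\tau)$. Take $E$ as in (2.1), and put $B^*=B+\min(1,\tau)E$. Then $B^*$ is $1$-lc, and $D_\lambda-(K_{\mathcal F}+B^*)$ is ample for all $\lambda\ge\tau$.

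Since $D_\tau$ is not big, we add one dimension. Let $p:\mathbb P=\mathbb P(\mathcal O\oplus\mathcal O(A_0))\to V$, with $A_0$ very ample. Let $\zeta$ be the tautological class, which is nef and big. Let $V_0\cong V$ be the section on which $\zeta$ is trivial.

The variety $\mathbb P$ is of klt type. By (1.5)(a) and (1.6), the foliation $p^{-1}\mathcal F$ is resolvable and $V_0+p^*B^*$ is $1$-lc. For $\lambda\ge\tau$ the divisor $\tilde D_\lambda=p^*D_\lambda+\zeta$ is big, and
$$\tilde D_\lambda-(K_{p^{-1}\mathcal F}+V_0+p^*B^*)=p^*(D_\lambda-K_{\mathcal F}-B^*)+2\zeta$$
is ample.

By (2.3) and (1.7), the $\tilde D_\lambda$ have a common semiample model on some interval $[\tau,\tau']$ with $\tau'>\tau$. So on a fixed resolution of $\mathbb P$ they decompose into a semiample part and a fixed part, both affine in $\lambda$. For rational $\lambda$, every section of a divisible multiple of $D_\lambda$ on $V_0$ extends to $\mathbb P$. Restricting the decomposition to the transform of $V_0$, we obtain a resolution $U\to V$ on which
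$$D_\lambda=P_\lambda+N_\lambda\qquad(\tau\le\lambda\le\tau').$$
Here $P_\lambda$ is semiample, $N_\lambda\ge0$, both are affine in $\lambda$, and $N_\lambda=N_\sigma(D_\lambda)$ for $\lambda>\tau$.

Fix $\mu\in(\tau,\tau')$, and let $V'$ be a good model of $D_\mu$, given by (2.3). We may assume that $q:U\to V'$ is a morphism. Then $P_\mu$ is numerically $q$-trivial and $N_\mu$ is $q$-exceptional. Since $\mu$ is an interior point, the same holds for $P_\tau$ and $N_\tau$. By the negativity lemma, $P_\tau=q^*D'_\tau$.

Thus $D'_\tau$ is semiample and not big. It defines a fibration $\Phi:V'\to W$ with $\dim W<\dim V$. A general complete intersection curve $Z$ in a general fibre has $A'\cdot Z>0$ and $(K'+\tau A')\cdot Z=0$. So $\tau$ and $\kappa\epsilon$ are rational, and 1) and 3) follow.

Finally, on $U$ we have $K-K'=N_\mu+\mu(A'-A)$, which is effective because $A$ is nef. So no foliated discrepancy decreases from $V$ to $V'$, and 2) holds. ∎

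**(2.12) Corollary.** *Let $(V,\mathcal F,B)$ be log canonical, with $V$ of klt type and $\mathcal F$ resolvable. For every ample $\mathbb Q$-divisor $A$, the ring $\bigoplus_kH^0(V,\lfloor k(K_{\mathcal F}+B+A)\rfloor)$ is finitely generated.*

*Proof.* If $K_{\mathcal F}+B+A$ is big, use (2.3). If it is pseudo-effective but not big, use (2.2) with $L=A$. Otherwise the ring is $\mathbb C$. ∎

## §3. Spectrum

**(3.1)** The next result needs neither resolvability nor any assumption on the singularities of $V$.

**Proposition.** *Let $(V,\mathcal F,B)$ be log canonical of rank $r$, and let $L$ be a nef and big line bundle with $\kappa\epsilon(V,\mathcal F,B,L)<0$. Then this number equals the ordinary Kodaira energy of a triple $(F,B_F,L_F)$, where $(F,B_F)$ is log smooth of dimension at most $r$ and $L_F$ is a nef and big line bundle. Each coefficient of $B_F$ is $1$ or a coefficient of $B$.*

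*Proof.* Take an ordinary log resolution $U\to V$ on which the algebraic part of $\mathcal F$ is given by a morphism. Let $B_U$ be the transform of $B$ plus the non-invariant exceptional divisors. Then $K_{\mathcal F,U}+B_U$ exceeds $K_{\mathcal F}+B$ by an effective exceptional divisor, so the Kodaira energy is unchanged. Now apply (1.8). ∎

**(3.2)** Consequently $\kappa\epsilon\ge-r-1$, by [F; (3.8)]. Han and Li [HL] proved the ascending chain condition for pseudo-effective thresholds of nef and big Cartier divisors on lc pairs of fixed dimension with coefficients in a DCC set. Hence, if $r$ is fixed and the coefficients of $B$ lie in a fixed DCC set, the negative Kodaira energies contain no infinite strictly decreasing sequence. This holds even when $\dim V$ is unbounded.

**(3.3)** The positivity assumptions of §2 cannot simply be omitted. If $L$ is merely big, then $\kappa\epsilon$ may be irrational already for $\mathcal F=T_V$ (see [HTT]). Without the ample summand in (2.3), a nef and big $K_{\mathcal F}$ need not have a canonical model [CMS].

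Resolvability is expected to hold for every foliation, but I have not been able to remove it from the hypotheses. It is used only to produce the models of (1.6).

**Conjecture.** *Theorems (2.2) and (2.3) hold for every log canonical foliation on a variety of klt type.*
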